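\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Flat line arrangements]{Flat K\"ahler metrics with conical singularities along line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to finitely many exceptions, the arrangements of complex lines in $\CP^2$ that carry a flat K\"ahler metric with cone angles less than $2\pi$. Once the number of lines exceeds an absolute constant, the arrangement is a Ceva arrangement and the metric is pulled back from the complete quadrilateral. This describes the equality case of the logarithmic Bogomolov-Miyaoka-Yau inequality for line arrangements with arbitrary stable weights. As a consequence, only finitely many cocompact lattices in $PU(2,1)$ arise from Hirzebruch's branched covering construction.
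\end{abstract}

\maketitle

\section{Introduction}

Line arrangements for which the Miyaoka-Yau inequality is an equality have been sought since Hirzebruch used them to construct ball quotients \cite{Hir83,Hir85,BHH}. The known examples come from hypergeometric functions and reflection groups \cite{DM,CHL}. In this paper we show that there is only one infinite family.

Let $\cL$ be a set of $n$ distinct lines in $\CP^2$ with weights $a_L=1-\beta_L>0$. A multiple point $p$ is a point lying on $d_p\geq 2$ of the lines, and we put $a_p=\frac12\sum_{L\ni p}a_L$. The pair $(\CP^2,\sum a_LL)$ is Calabi-Yau and klt when
\begin{equation}\label{cy}
\sum_L a_L=3,\qquad a_L<1,\qquad a_p<1 \quad\text{for all } L \text{ and } p.
\end{equation}
It then has a weak Ricci-flat K\"ahler metric $g_{RF}$, unique up to scale. Under the Troyanov conditions ($a_L<a_p$ whenever $p\in L$ and $d_p\geq3$), de Borbon and Spotti \cite{dBS} proved that $g_{RF}$ is asymptotic to a flat cone at each multiple point. They proposed a formula for the $L^2$ norm of its curvature, whose right hand side is the value of the quadratic form
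\begin{equation}\label{E}
E(a)=\sum_{d_p\geq3}a_p^2+\sum_{\substack{p=H\cap K\\ d_p=2}}a_Ha_K-\frac13\Big(\sum_La_L\Big)^2 .
\end{equation}

Assuming \eqref{cy}, we have $E(a)\geq0$, with equality if and only if there is a polyhedral K\"ahler (PK) metric on $\CP^2$ with cone angle $2\pi\beta_L$ along each $L$; see \cite[Theorem 1.12]{Pan09} and \cite[Theorem 1.1]{dBP2}. We say that $(\cL,a)$ is \emph{flat} if \eqref{cy} holds and $E(a)=0$.

The basic example is the following. Take an integer $m\geq2$ and $\mu_1,\mu_2,\mu_3>0$ with $m(\mu_j+\mu_k)\leq1$ for $j\neq k$. The \emph{weighted Ceva arrangement} consists, for $\{i,j,k\}=\{1,2,3\}$, of
\begin{equation}\label{ceva}
\begin{aligned}
&\text{the $m$ lines } x_j^m=x_k^m, &&\text{each of weight } \mu_j+\mu_k,\\
&\text{the line } x_i=0, &&\text{of weight } 1-m(\mu_j+\mu_k).
\end{aligned}
\end{equation}
Lines of weight zero are omitted. This arrangement is flat. Its metric is the pull-back under $[x_1:x_2:x_3]\mapsto[x_1^m:x_2^m:x_3^m]$ of the PK metric of the complete quadrilateral with weights $\mu_i+\mu_j$, where $0\leq i<j\leq3$ and $\mu_0=1-\mu_1-\mu_2-\mu_3$. We prove a converse.

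\begin{theorem}\label{thm1}
There is an absolute constant $n_0$ such that every flat weighted arrangement with more than $n_0$ lines is projectively equivalent to a weighted Ceva arrangement \eqref{ceva}. Up to projective equivalence, only finitely many other line arrangements admit flat weights.
\end{theorem}

The form $E$ is homogeneous, so the theorem is not confined to the Calabi-Yau regime. Call a positive weight vector \emph{stable} if all $a_L$ and $a_p$ are less than $\frac13\sum a_L$. This is automatic when $D=\sum a_LL$ is klt and $K_{\CP^2}+D$ is nef. Under the Troyanov conditions the logarithmic Chern numbers of \cite{dBS} satisfy $3c_2-c_1^2=3E(a)$. Theorem \ref{thm1} therefore describes the stable equality case of the logarithmic Bogomolov-Miyaoka-Yau inequality \cite{Langer} for every sign of the curvature. In negative curvature we obtain:

\begin{corollary}\label{cor1}
Consider the cocompact lattices $\Gamma\subset PU(2,1)$ for which there is a line arrangement $\cL$ such that $\mathbb B^2/\Gamma$ is the blow-up of $\CP^2$ at the points with $d_p\geq3$, and the branch divisor of $\mathbb B^2\to\mathbb B^2/\Gamma$ is the total transform of $\cL$. Only finitely many $\cL$ occur, up to projective equivalence, and only finitely many $\Gamma$, up to conjugacy.
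\end{corollary}

\begin{remark}
We comment on the scope of these results and on earlier work.
\begin{itemize}
\item The classification of arrangements with a stable zero of $E$ is posed as a problem by de Borbon and Panov \cite{dBP1}. For equal weights it goes back to Hirzebruch \cite{Hir85}. The classification results that we know of in the literature concern real arrangements. Panov \cite{Pan18} determined those with equal weights, and de Borbon \cite{dB} gave another proof. The relation of the real case to Veselov's $\vee$-systems is studied in \cite{dBPV}. Theorem \ref{thm1} assumes neither reality nor any relation between the weights.
\item Exceptions exist. The five primitive reflection groups of rank three give flat arrangements, the largest with $45$ lines. Further examples are restrictions of reflection arrangements of higher rank \cite{CHL}. Our proof \emph{does not list the exceptions and does not give a value for $n_0$}.
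\end{itemize}
\end{remark}

\subsection*{Outline of proof of Theorem \ref{thm1}}

We start from a theorem of de Borbon and Panov \cite{dBP3}, which attaches to a flat arrangement a Hermitian product on $\C^3$ and a pencil of flat logarithmic connections. Lines meeting at a double point are orthogonal, so double points are rare. We show that the residues of the connections are infinitesimally rigid, and this has two local consequences.

First, the cross-ratio at a quadruple point belongs to a fixed finite set. Second, the monodromy is unitary, and comparing the invariant form with Euler's beta integral at the triple points gives an identity between gamma functions. This identity forces coincidences among the weights along every closed chain of triple points.

Now let $n\to\infty$. The coincidences imply that the angle between two lines through a triple point typically satisfies a bilinear equation. We deduce that almost all triple points lie on a small number of real tori, each ruled by three pencils of lines. The inequality $E(1,\dots,1)\geq0$ then has to be asymptotically sharp. Together with the restriction on cross-ratios, this leaves room for just one torus. Finally, a single line that does not fit this torus would force a linear number of such lines. Passing from approximate to exact structure in this way is a strategy familiar from the work of Green and Tao on ordinary lines \cite{GT}.

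\subsection*{Organization of the paper}
\begin{itemize}
\item \emph{Background: section \ref{background}.} We recall the results of \cite{dBP3} and fix notation.
\item \emph{Main result: sections \ref{linear}, \ref{local} and \ref{large}.} These contain the linear theory, the constraints at quadruple and triple points, and the analysis of large arrangements.
\item \emph{Application: section \ref{ball}.} We prove Corollary \ref{cor1}.
\end{itemize}

\section{Background}\label{background}

\subsection{Dunkl connections (\cite{CHL,dBP3})}
We regard points and lines of $\CP^2$ as subspaces of $V=\C^3$. Given a Hermitian product, let $\nu_L$ be a unit normal to $L$ and let $\ell_L=\langle\cdot,\nu_L\rangle$. Write $P_L$ and $P_p$ for the orthogonal projections onto $L^\perp$ and $p^\perp$, and set
\[
A_L=a_LP_L,\qquad \Sigma_p=\sum_{L\ni p}A_L .
\]
Two lines are called orthogonal if their normals are. The next result is \cite[Theorem A and sections 2--3]{dBP3}; the form denoted there by $Q$ is $-E$.

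\begin{theorem}[de Borbon-Panov]\label{dbp}
If $a$ is stable, then $E(a)\geq0$ and there is a Hermitian product for which $\sum_LA_L=\frac13(\sum a_L)\Id$. If in addition $E(a)=0$, this product satisfies
\begin{equation}\label{dunkl}
\Sigma_p=a_pP_p\ \text{ if } d_p\geq3,\qquad P_HP_K=0\ \text{ if $H\cap K$ is a double point}.
\end{equation}
\end{theorem}

Until the end of section \ref{large}, $(\cL,a)$ is flat and $V$ carries this product, so $\sum A_L=\Id$. Equation \eqref{dunkl} gives Kohno's relations
\begin{equation}\label{kohno}
[P_H,\Sigma_p]=0\qquad\text{for all } p\in H .
\end{equation}
They imply that $\Omega=\sum_LA_L\,d\log\ell_L$ satisfies $\Omega\wedge\Omega=0$. Hence the connection $\nabla^\kappa=d-\kappa\Omega$ on $V^\circ=V\setminus\bigcup L$ is flat for every $\kappa\in\C$. Note also the symmetry $\Omega(u)v=\Omega(v)u$.

\subsection{Identities along a line}
Fix $H\in\cL$. For a multiple point $q\in H$, let $\lambda_q$ be a linear form on $H$ with kernel $q$. Put $c_q=a_q-a_H$ if $d_q\geq3$, and $c_q=0$ if $d_q=2$. Then
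\[
\ell_H\circ(\Sigma_q-A_H)=c_q\ell_H .
\]
If $d_q\geq3$ then $c_q>0$, because at most one line through $q$ is orthogonal to $H$. From $\Id=A_H+\sum_{q\in H}(\Sigma_q-A_H)$ we get
\begin{equation}\label{line}
\sum_{q\in H}c_q=1-a_H,\qquad \sum_{q\in H}\Sigma_q|_H=\Id_H .
\end{equation}
In particular $H$ contains at least two multiple points.

Let $\Omega'=\Omega-A_H\,d\log\ell_H$ and $\omega=\sum_qc_q\,d\log\lambda_q$. At points of $H$, and for $v\in H$, we have
\begin{equation}\label{restr}
\Omega'(v)=\sum_{q\in H}\frac{\lambda_q(v)}{\lambda_q}(\Sigma_q-A_H),\qquad \ell_H\circ\Omega'(v)=\omega(v)\,\ell_H .
\end{equation}

Suppose that $H\cap K=p$ is a triple point. Then $a_p-A_H-A_K$ has rank one on $p^\perp$, and the vanishing of its determinant reads
\begin{equation}\label{angle}
\tr(A_HA_K)=(a_p-a_H)(a_p-a_K).
\end{equation}

\subsection{Counting multiple points}
Let $t_d$ be the number of points of multiplicity $d$ and let $\one=(1,\dots,1)$.

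\begin{lemma}\label{count}
We have $t_2=O(n^{3/2})$ and
\begin{equation}\label{hirz}
12E(\one)=4t_2+3t_3-4n-\sum_{d_p\geq5}d_p(d_p-4)\ \geq\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
At most one line is orthogonal to two given lines. The orthogonality graph therefore has no $4$-cycle, so it has $O(n^{3/2})$ edges. The identity in \eqref{hirz} follows from $\sum_pd_p(d_p-1)=n(n-1)$. The form $E$ is non-negative on the open set of stable weights and vanishes at $a$. Thus $a$ lies in its kernel, and $E(a+tb)=t^2E(b)$ shows that $E$ is positive semi-definite.
\end{proof}

\section{Linear theory}\label{linear}

\subsection{Deformations of the arrangement}
We extend elements of $\Hom(L^\perp,L)$ and $\Hom(p^\perp,p)$ by zero to endomorphisms of $V$, and we use the Hilbert-Schmidt norm. Let $W=(W_L)$ with $W_L\in\Hom(L^\perp,L)$, and put $w_L=W_L\nu_L$. We call $W$ \emph{admissible} if for each $p$ with $d_p\geq3$ there is $B_p\in\Hom(p^\perp,p)$ such that
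\begin{equation}\label{adm}
(1-P_p)W_H=B_pP_H\qquad\text{for all } H\ni p .
\end{equation}
This says that moving the normals to $\nu_L+\varepsilon w_L$ preserves all incidences to first order. The families $W_L=(1-P_L)YP_L$ with $Y\in\End V$ are admissible, and we call them \emph{trivial}.

\begin{lemma}\label{vanish}
Let $W$ be admissible and let $\dot\Sigma_p=\sum_{H\ni p}a_HW_H$. The conditions
\[
\text{\rm(i)}\ \ \sum_La_LW_L=0,\qquad\qquad \text{\rm(ii)}\ \ P_p\dot\Sigma_p=0\ \text{ for every multiple point } p
\]
are equivalent, and they imply $W=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the equivalence.} Let $k_H$ be the number of points $p\in H$ with $d_p\geq3$. If $H\cap K$ is a double point, then $W_H$ and $W_K$ are orthogonal. Therefore
\[
\Big|\sum_La_LW_L\Big|^2=\sum_{d_p\geq3}|\dot\Sigma_p|^2-\sum_H(k_H-1)a_H^2|w_H|^2 .
\]
For $d_p\geq3$, equations \eqref{dunkl} and \eqref{adm} give $(1-P_p)\dot\Sigma_p=a_pB_p$ and
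\[
|(1-P_p)\dot\Sigma_p|^2=a_p\sum_{H\ni p}a_H|(1-P_p)w_H|^2 .
\]
For a fixed $H$, the two identities \eqref{line} give
\[
\sum_{p\in H,\,d_p\geq3}a_p|(1-P_p)w_H|^2=(k_H-1)a_H|w_H|^2+\sum_{K:\,d_{H\cap K}=2}a_K|P_Kw_H|^2 .
\]
Combining these three formulas, we find
\[
\Big|\sum_La_LW_L\Big|^2=\sum_{d_p\geq3}|P_p\dot\Sigma_p|^2+\sum_{\substack{p=H\cap K\\ d_p=2}}a_Ha_K\big(|P_KW_H|^2+|P_HW_K|^2\big).
\]
At a double point, (ii) says that $P_KW_H=P_HW_K=0$. So (i) and (ii) are equivalent. We now assume both.

\emph{Step 2: an identity along each line.} We have
\begin{equation}\label{linW}
[W_H,\Sigma_p]+[P_H,\dot\Sigma_p]=0\qquad\text{for all } p\in H .
\end{equation}
For $d_p\geq3$ the two terms are $\pm a_pB_pP_H$. For $d_p=2$ the equation follows from $P_KW_H=P_HW_K=0$. Work over $\C[\varepsilon]/(\varepsilon^2)$ and replace $P_L$ by $P_L+\varepsilon W_L=(\nu_L+\varepsilon w_L)\otimes\ell_L$. By \eqref{linW} the relations \eqref{kohno} persist. Hence the deformed form $\Omega$ still satisfies $\Omega\wedge\Omega=0$ and $\Omega(u)v=\Omega(v)u$. By (ii), equation \eqref{restr} holds for it with the same $\omega$.

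Fix $H$ and $v\in H$, and write $\nu=\nu_H$ and $y=\Omega(v)v$. Then $\Omega(\nu)y=\Omega(v)\Omega(v)\nu$. We apply $\ell_H$ and let the base point tend to a general point $x\in H$. By \eqref{restr} the right hand side tends to $\omega(v)^2$, and $\ell_H(y)$ vanishes on $H$. The left hand side is
\[
a_H\,\frac{\ell_H(y)}{\ell_H}+\ell_H(\Omega'(y)\nu).
\]
Since $\partial_\nu(\Omega(v)v)=\partial_v(\Omega(v)\nu)$, it tends to $a_H\partial_v\omega(v)+\omega(y)$. So on $H$,
\begin{equation}\label{riccati}
\omega(y)=\omega(v)^2-a_H\,\partial_v\omega(v).
\end{equation}

\emph{Step 3: vanishing.} The right hand side of \eqref{riccati} does not involve $\varepsilon$. Hence $\omega(D(v)v)=0$ at $x$, where
\[
D(v)=\sum_{q\in H}\frac{\lambda_q(v)}{\lambda_q(x)}\,\dot\Sigma_q|_H\ \in\End H .
\]
Each $\dot\Sigma_q$ kills $q$ and has image in $q$, so $D(v)$ is trace free. By (i), $D(v)x=D(x)v=0$. Thus $D(v)$ has image in $\C x$. As $\omega(x)=1-a_H\neq0$, we conclude that $D(v)v=0$ for all $v$ and all general $x$. Taking residues gives $\dot\Sigma_q|_H=0$. This holds for at least two lines $H\ni q$, so $\dot\Sigma_q=0$.

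Now \eqref{linW} applied to $\nu_H$ gives $(a_H+c_q)w_H=\Sigma_qw_H\in q^\perp$. So $w_H\in H$ is orthogonal to two distinct points of $H$, and $w_H=0$.
\end{proof}

\subsection{Main result}
Let $\mathcal P$ be the complex manifold of tuples $(\Pi_L)_{L\in\cL}$ of rank one idempotents of $V$, not necessarily Hermitian. A tangent vector at $P=(P_L)$ has the form $\dot P_L=U_L+W_L^*$ with $U_L,W_L\in\Hom(L^\perp,L)$. The linearization of \eqref{kohno} is
\begin{equation}\label{lin}
[\dot P_H,\Sigma_p]+[P_H,\dot\Sigma_p]=0\quad\text{for all } p\in H,\qquad\text{where } \dot\Sigma_p=\sum_{K\ni p}a_K\dot P_K .
\end{equation}

\begin{proposition}\label{rigid}
Every admissible $W$ is trivial. Every solution of \eqref{lin} has the form $\dot P_L=[Y,P_L]$ with $Y\in\End V$.
\end{proposition}

\begin{proof}
Add a trivial family to $W$ so as to minimize $\sum a_L|W_L|^2$. The minimizer satisfies (i), so it vanishes by Lemma \ref{vanish}.

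Let $\dot P=U+W^*$ solve \eqref{lin}. Multiplying on the left by $1-P_p$ shows that $U$ is admissible. Taking adjoints, so is $W$. By the first part, we can subtract some $([Y,P_L])$ and assume $W=0$.

If $d_p\geq3$, then \eqref{lin} shows that the trace free endomorphism $P_p\dot\Sigma_p$ of $p^\perp$ commutes with three distinct projections $P_H$. It is therefore zero. If $d_p=2$, then \eqref{lin} reads $P_KU_H=P_HU_K$, and both sides vanish because their images are orthogonal. So $U$ satisfies (ii), and $U=0$.
\end{proof}

\begin{corollary}\label{finite}
For each $n$, only finitely many projective classes of arrangements of $n$ lines admit flat weights.
\end{corollary}

\begin{proof}
There are finitely many incidence types, and flatness depends only on the incidence type and the weights. The realizations of a given type form a quasi-projective variety. If the type admits flat weights, Proposition \ref{rigid} shows that the Zariski tangent space at every point is the tangent space of the $PGL(V)$-orbit. So all orbits are open, and there are finitely many.
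\end{proof}

\section{Constraints at multiple points}\label{local}

\subsection{Quadruple points}
We apply rigidity to a deformation modelled on the Schlesinger equations. At a multiple point it is a combination of the bending flows of Kapovich and Millson \cite{KM}.

\begin{proposition}\label{quad}
There is a finite set $\mathcal Z\subset\C\setminus\{0,1\}$, independent of the arrangement, that contains the cross-ratio of the four lines through any quadruple point, taken in any order.
\end{proposition}

\begin{proof}
\emph{Step 1: a deformation.} Let $\phi:\C^*\to\R$ be any group homomorphism, and let $\ell_0$ be a linear form vanishing at no multiple point. Put
\[
\phi_{HK}=\phi_{KH}=\phi\big(\det(\ell_H,\ell_K,\ell_0)\big),\qquad \dot P_H=\Big[P_H,\sum_{K\neq H}\phi_{HK}A_K\Big].
\]
Fix a multiple point $p$ spanned by a vector $e$, a line $H\ni p$, and a multiple point $q\neq p$ on $H$. The forms $\ell_K$ with $q\in K\neq H$ are proportional modulo $\ell_H$. So $\phi_{HK}-\phi(\ell_K(e))$ is the same for all these $K$. Using \eqref{kohno} at each such $q$, we obtain
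\[
\dot P_H=\Big[P_H,\sum_{K\not\ni p}\phi(\ell_K(e))A_K\Big]+\dot P_H',\qquad
\dot P'_H=\Big[P_H,\sum_{p\in K\neq H}\phi_{HK}A_K\Big].
\]
The first term is a simultaneous conjugation of the $P_H$ with $H\ni p$. The second commutes with $\Sigma_p$ and satisfies $\sum_{H\ni p}a_H\dot P_H'=0$. Hence $\dot P$ solves \eqref{lin}. By Proposition \ref{rigid}, the family $(\dot P_H')_{H\ni p}$ is also an infinitesimal conjugation.

\emph{Step 2: multiplicative relations.} Let $d_p=4$. Number the four lines and write $(ij)=\det(\ell_i,\ell_j,\ell_0)$. Their cross-ratio $z$ satisfies
\[
z=\frac{(12)(34)}{(13)(24)},\qquad 1-z=\frac{(14)(23)}{(13)(24)} .
\]
Let $u_i\in\R^3$ be the trace free part of $A_i|_{p^\perp}$. The $u_i$ point in distinct directions and sum to zero. Up to a constant factor, $\dot P'$ is the vector field $\dot u_i=\sum_j\phi_{ij}\,u_i\times u_j$. By Step 1 it annihilates the inner products and determinants of the $u_i$, since these are polynomials in traces.

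Adding $t_i+t_j$ to $\phi_{ij}$ changes the field by an infinitesimal rotation. So we can assume that $\phi_{12}=\phi(z)$, that $\phi_{23}=\phi(1-z)$, and that the other $\phi_{ij}$ vanish. Differentiating $\langle u_1,u_4\rangle$, $\langle u_3,u_4\rangle$ and $\det(u_1,u_3,u_4)$ gives
\begin{gather*}
\phi(z)\det(u_1,u_2,u_4)=\phi(1-z)\det(u_3,u_2,u_4)=0,\\
\phi(z)\,\langle u_1\times u_2,u_3\times u_4\rangle+\phi(1-z)\,\langle u_3\times u_2,u_4\times u_1\rangle=0 .
\end{gather*}

If the $u_i$ span $\R^3$, then any three of them do. Taking $\phi=\log|\cdot|$ gives $z=e^{\pm i\pi/3}$.

Otherwise the $u_i$ are coplanar and $z$ is real. The two coefficients in the last equation do not both vanish, for then one $u_i$ would be opposite in direction to two others. As $\phi$ is arbitrary, $z$ and $1-z$ are multiplicatively dependent.

\emph{Step 3: finiteness.} In the real case $z^r(1-z)^s=1$ for some integers $(r,s)\neq(0,0)$, so $z$ is algebraic. A field automorphism of $\C$ carries $(\cL,a)$ to a flat arrangement with the same weights. By Step 2, all conjugates of $z$ are therefore real. The function $r\log|t|+s\log|1-t|$ has at most one critical point, hence at most four real zeros. So $z$ has degree at most $4$.

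It remains to bound the Weil height $h(z)$, as in \cite{CZ}. The numbers $|z|$ and $|1-z|$ are integer powers of one number $w$. After dividing by a power of $w$, the relation $z+(1-z)=1$ becomes $w^i\pm w^j\pm1=0$ with $0\leq j\leq i$. Replacing $w$ by $1/w$ if needed, we have $j\leq i/2$. Then $ih(w)\leq jh(w)+\log2$, so $h(z)\leq ih(w)\leq2\log2$. Northcott's theorem finishes the proof.
\end{proof}

\subsection{Triple points}
We first need an invariant metric. Dunkl connections on $\C^2$ in general have none \cite{dBP4}, so here again we use rigidity.

\begin{lemma}\label{unitary}
For all small real $\kappa$, the connection $\nabla^\kappa$ preserves a positive definite Hermitian form.
\end{lemma}

\begin{proof}
The group $\pi_1(V^\circ)$ is generated by meridians $g_L$, one for each line. The local fundamental group at $p$ gives the following relations. There are words $g_{H,p}$ for $H\ni p$, conjugate to $g_H$ in the free group on the $g_L$, which commute in $\pi_1(V^\circ)$ with their product $g_p$ taken in a suitable order.

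For $\Pi\in\mathcal P$, put $M(g_L)=1+(e^{2\pi i\kappa a_L}-1)\Pi_L$ and extend $M$ to words. The map
\[
\Theta(\kappa,\Pi)=\kappa^{-2}\big(M(g_{H,p})M(g_p)-M(g_p)M(g_{H,p})\big)_{p\in H}
\]
is holomorphic across $\kappa=0$, where its components are $-4\pi^2a_H[\Pi_H,\sum_{K\ni p}a_K\Pi_K]$. Take a slice through $P$ complementary to the conjugation orbit. By Proposition \ref{rigid}, $\Theta(0,\cdot)$ is an immersion on the slice at $P$. So for small $\kappa$ the map $\Theta(\kappa,\cdot)$ is injective on a fixed neighbourhood of $P$ in the slice. It follows that any two zeros of $\Theta(\kappa,\cdot)$ near $P$ are conjugate by a matrix near the identity.

Let $\rho$ be the monodromy of $\nabla^\kappa$, with $\kappa\neq0$ small and real. The matrix $\rho(g_L)$ is conjugate to $\exp(2\pi i\kappa A_L)$ and equals $1+2\pi i\kappa A_L+O(\kappa^2)$. Hence $\rho$ is given by a zero $(\Pi_L)$ of $\Theta(\kappa,\cdot)$ that tends to $P$ as $\kappa\to0$. The representation $(\rho^*)^{-1}$ is given by the zero $(\Pi_L^*)$. So $\rho^*G\rho=G$ for some $G$ near the identity, and $G+G^*$ is the required form.
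\end{proof}

The next result is the main constraint on the weights.

\begin{proposition}\label{cycle}
Let $L_0,L_1,\dots,L_r=L_0$ be lines of $\cL$ such that each $p_s=L_{s-1}\cap L_s$ is a triple point. Then the two lists
\[
\big(a_{p_s}-a_{L_{s-1}}\big)_{s=1}^r\qquad\text{and}\qquad\big(a_{p_s}-a_{L_s}\big)_{s=1}^r
\]
agree up to order.
\end{proposition}

\begin{proof}
Let $\kappa>0$ be small and fix a parallel metric for $\nabla^\kappa$.

\emph{Step 1: an invariant of each line.} Near a general point of $H$, the parallel covectors of the form $\ell_H^{-\kappa a_H}\cdot(\text{holomorphic})$ form a one-dimensional space. By \eqref{restr} it is spanned by a covector
\begin{equation}\label{theta}
\theta_H=\ell_H^{-\kappa a_H}\Big(\prod_{q\in H}\lambda_q^{-\kappa c_q}\,d\ell_H+O(\ell_H)\Big).
\end{equation}
Different branches of $\theta_H$ differ by constants of modulus one, and the set of general points of $H$ is connected. So the squared length $R_H(\kappa)$ of $\theta_H$ is a constant that depends only on $H$ and $\kappa$.

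\emph{Step 2: the model at a triple point.} Let $p=\C e$ be a triple point with lines $H_1,H_2,H_3$. No two eigenvalues of $\kappa\Sigma_p$ differ by a non-zero integer. By the normal form for non-resonant flat logarithmic connections (see \cite[section 2.2]{dBP2}), a holomorphic change of frame near $e$, equal to the identity at $e$, takes $\nabla^\kappa$ to
\[
d-\kappa\sum_{k=1}^3A_{H_k}\,d\log\ell_{H_k}.
\]

Identify $V/p$ with $\C^3/\C(1,1,1)$ so that $H_k=\{z_i=z_j\}$ for $\{i,j,k\}=\{1,2,3\}$. Put $\mu_k=a_p-a_{H_k}>0$, so that $a_{H_k}=\mu_i+\mu_j$. On $V/p$ the three residues have kernels $H_k$, traces $\mu_i+\mu_j$, and scalar sum. These properties determine them, because three non-zero nilpotent $2\times2$ matrices with distinct kernels are linearly independent. The model is therefore the Lauricella connection \cite{CHL}. Its parallel covectors that annihilate $p$ are spanned by the differentials of
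\[
F_k=\int_{z_i}^{z_j}\prod_{l=1}^3(t-z_l)^{-\kappa\mu_l}\,dt .
\]

This rank two system is irreducible. So our metric restricts to a multiple of the intersection form on twisted cycles \cite{DM}. By the formula for the self-intersection of a twisted interval \cite{KY},
\[
|dF_k|^2=C_p(\kappa)\,\frac{\sin\pi\kappa(\mu_i+\mu_j)}{\sin\pi\kappa\mu_i\ \sin\pi\kappa\mu_j},
\]
with $C_p(\kappa)$ independent of $k$. By Euler's beta integral, the leading term of $dF_k$ along $H_k$ is, up to a factor of modulus one,
\[
\frac{\Gamma(1-\kappa\mu_i)\,\Gamma(1-\kappa\mu_j)}{\Gamma(1-\kappa a_{H_k})}\,
(z_j-z_i)^{-\kappa a_{H_k}}(z_i-z_k)^{-\kappa\mu_k}\,d(z_j-z_i).
\]

\emph{Step 3: comparison.} Compare this with \eqref{theta} as the base point tends to $e$ along $H_k$. In the new frame, $\theta_{H_k}$ equals $dF_k$ divided by the quotient of gamma functions above, times a constant whose modulus is the exponential of an affine function of $\kappa$. Put
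\[
\psi(t)=\log\frac{\Gamma(1-t)^2\sin\pi t}{\pi t}=\log\frac{\Gamma(1-t)}{\Gamma(1+t)}
=2\gamma t+2\sum_{j\geq3\text{ odd}}\frac{\zeta(j)}{j}\,t^j ,
\]
where $\gamma$ is Euler's constant. We have
\[
-\psi(\kappa\mu_i)-\psi(\kappa\mu_j)=\psi(\kappa\mu_k)-\sum_{l=1}^3\psi(\kappa\mu_l).
\]
So for each line $H$ through $p$,
\[
\log R_H(\kappa)-\psi(\kappa a_H)=\psi\big(\kappa(a_p-a_H)\big)+C'_p(\kappa)+(\text{affine in }\kappa),
\]
where $C_p'(\kappa)$ does not depend on $H$. The left hand side does not depend on $p$. Summing along the closed chain, we see that
\[
\sum_{s=1}^r\Big(\psi\big(\kappa(a_{p_s}-a_{L_{s-1}})\big)-\psi\big(\kappa(a_{p_s}-a_{L_s})\big)\Big)
\]
is affine in $\kappa$ for small $\kappa>0$. The two lists consist of positive numbers and have the same $j$-th power sum for every odd $j\geq3$. Hence they agree up to order.
\end{proof}

\section{Large arrangements}\label{large}

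We now consider sequences of flat arrangements with $n\to\infty$, and we pass to subsequences freely. All objects depend on the term of the sequence. A set of multiple points, or of pairs of lines, is \emph{dense} if it has at least $cn^2$ elements, with $c>0$ independent of the term. Each line contains fewer than $n$ multiple points, so a dense set involves an unbounded number of lines.

\subsection{Triple points lie on tori}
A \emph{frame} is an unordered triple of mutually orthogonal points, called its vertices. We represent them by an orthonormal basis $e_1,e_2,e_3$, with coordinates $x_1,x_2,x_3$. The lines $x_i=0$ are its \emph{sides}. A \emph{torus} in this frame is a set
\[
\T=\big\{\,|x_1|^2:|x_2|^2:|x_3|^2=\mu_1:\mu_2:\mu_3\,\big\}\subset\CP^2,\qquad\mu_i>0 .
\]
Its \emph{rulings} are the lines joining a vertex to a point of $\T$. The rulings through $e_1$ form a circle in the pencil at $e_1$. This pencil is a round sphere, and the poles of the circle are two of the sides. So a circle of rulings determines the frame. A triple point is \emph{carried} by $\T$ if its three lines are rulings of $\T$, one through each vertex.

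\begin{lemma}\label{frame}
Let $p$ be a triple point off the sides of a frame, with lines $L_i\ni e_i$. Let $x\in p$ be a unit vector and put $\mu_i=a_p|x_i|^2$. Then $\langle A_{L_i}e_j,e_j\rangle=\mu_k$ for $\{i,j,k\}=\{1,2,3\}$. In particular, $\mu_k$ is determined by $L_i$ alone, and also by $L_j$ alone.
\end{lemma}

\begin{proof}
The operator $A_{L_i}$ kills $e_i$ and $x$. So for some $t>0$, its $(j,j)$ entry is $t|x_k|^2$ and its $(j,k)$ entry is $-tx_j\bar x_k$. The other two lines contribute nothing to the $(j,k)$ entry of $\Sigma_p=a_p(1-xx^*)$. Hence $t=a_p$.
\end{proof}

The next lemma plays the part of the Lenz configurations in the unit distance problem. Its first step is a standard argument on dense point-hyperplane incidences; compare \cite{AS}.

\begin{lemma}\label{lenz}
Suppose that $\tr(A_HA_K)=f(H)g(K)$ on a dense set of pairs $(H,K)$, for positive functions $f$ and $g$. Then there are orthogonal points $q,q'$ such that $q\in H$ and $q'\in K$ on a dense subset.
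\end{lemma}

\begin{proof}
Put $X_H=A_H/f(H)$ and $Y_K=A_K/g(K)$, so that $\tr(X_HY_K)=1$ on the given set. By convexity there are at least $c^{10}n^{11}$ tuples $(H,K_1,\dots,K_{10})$ with every $(H,K_i)$ in the set. Since $\dim\End V=9$, in each tuple some $Y_{K_j}$ is a linear combination of its predecessors. Pairing with $X_H$ shows that the coefficients sum to one.

By the pigeonhole principle, we can fix $j$ and all $K_i$ with $i\neq j$ and retain a dense set of pairs $(H,K_j)$. Let $S'$ be the complex affine span of the $Y_{K_i}$ with $i<j$, and let
\[
S=\{X\in\End V:\ \tr(XY)=1\text{ for all }Y\in S'\}.
\]
For our pairs, $X_H\in S$ and $Y_K\in S'$. By B\'ezout's theorem, the varieties of rank one matrices in $S$ and in $S'$ have a bounded number of irreducible components. We pass to a dense subset on which $X_H\in Z$ and $Y_K\in Z'$, for fixed components $Z\subset S$ and $Z'\subset S'$.

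Let $\mathcal X$ be the set of images of matrices in $Z$, and $\mathcal Y$ the set of kernels of matrices in $Z'$. These are irreducible constructible subsets of $\CP^2$ and of its dual. They contain the points $H^\perp$ and the lines $K$ respectively, so both are infinite. No point of $\mathcal X$ lies on a line of $\mathcal Y$, because $\tr(XY)=1$.

The set $\mathcal X$ contains all but finitely many points of some projective curve. Every line of $\mathcal Y$ meets this curve, and must do so at the missing points. By irreducibility, all lines of $\mathcal Y$ pass through one point $q'\in\overline{\mathcal X}$. Dually, $\mathcal X$ is contained in a line, which we write as $q^\perp$. Then $q\in H$, $q'\in K$ and $q'\perp q$.
\end{proof}

\begin{proposition}\label{tori}
Every dense set of triple points has a dense subset carried by a single torus.
\end{proposition}

\begin{proof}
Name the three lines through each point $H,K,L$. After passing to a dense subset, one of the following holds at every point: the three weights are distinct, they are all equal, or $a_H\neq a_K=a_L$.

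\emph{Step 1: Lemma \ref{lenz} applies to two lines of different weights.} Suppose $a_H\neq a_K$. For $p=H\cap K$ put $\alpha(H,K)=a_p-a_H$ and $\alpha'(H,K)=a_p-a_K$, so that $\alpha\neq\alpha'$. The pairs $(H,K)$ are the edges of a bipartite graph. By the Cauchy-Schwarz inequality it has at least $c^4n^4$ closed walks of length four. So there is an edge $(H_0,K_0)$ such that $(H_0,K)$ and $(H,K_0)$ are edges for a dense set of edges $(H,K)$.

Apply Proposition \ref{cycle} to the chain $H,K,H_0,K_0,H$. It shows that the lists
\begin{gather*}
\alpha(H,K),\quad \alpha'(H_0,K),\quad \alpha(H_0,K_0),\quad \alpha'(H,K_0),\\
\alpha'(H,K),\quad \alpha(H_0,K),\quad \alpha'(H_0,K_0),\quad \alpha(H,K_0)
\end{gather*}
agree up to order. Their first entries differ. So each first entry equals one of the last three entries of the other list, and those depend on $H$ alone or on $K$ alone. On a dense subset the matching is always the same. Equation \eqref{angle} then gives $\tr(A_HA_K)=f(H)g(K)$.

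If all three weights are equal, then \eqref{angle} gives $\tr(A_HA_K)=a_Ha_K/4$, and Lemma \ref{lenz} applies directly.

\emph{Step 2: finding the frame.} In the first two cases we apply Lemma \ref{lenz} successively to $(H,K)$, $(H,L)$ and $(K,L)$. Two distinct lines have only one common point, so the centres found for the same family of lines coincide. We obtain mutually orthogonal points $q_1\in H$, $q_2\in K$ and $q_3\in L$.

In the third case we apply it to $(H,K)$ and $(H,L)$. We get $q_1\in H$, $q_2\in K$ and $q_3\in L$, with $q_2,q_3\perp q_1$. Also $q_2\neq q_3$, since the point $K\cap L$ varies. Let $e_2,e_3$ be unit vectors spanning $q_2,q_3$. Because $a_K=a_L$ and $\Sigma_p=a_pP_p$, the reflection $s_H=1-2P_H$ exchanges $K$ and $L$. An unbounded number of lines $H$ contain at least two of our points, and for these $s_He_2=e^{i\vartheta}e_3$ for some real $\vartheta$. The normal of $H$ is then spanned by $e_2-e^{i\vartheta}e_3$, and $\langle s_He_2,e_2\rangle$ is real. If $\langle e_3,e_2\rangle\neq0$, this leaves at most two choices for $H$. Hence $q_2\perp q_3$.

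\emph{Step 3: finding the torus.} Discard the $O(n)$ points on the sides of the frame. By Lemma \ref{frame}, $\mu_3$ is a function of $H$ and also a function of $K$. The values taken by fewer than $cn/2$ of the lines $H$ account for at most $cn^2/2$ of our $cn^2$ points. There are at most $2/c$ other values. So $\mu_3$ is constant on a dense subset. We treat $\mu_1$ and $\mu_2$ in the same way.
\end{proof}

\subsection{There is only one torus}

\begin{proposition}\label{one}
Along a subsequence, there is a torus $\T$ such that $\cL$ contains $n/3+o(n)$ rulings of $\T$ through each vertex.
\end{proposition}

The proof occupies the rest of this subsection. Proposition \ref{tori} holds for arbitrary sequences, so it has a uniform version. For each $\epsilon>0$ there is $\delta>0$ such that, for large $n$, any set of at least $\epsilon n^2$ triple points contains $\delta n^2$ points carried by one torus. We apply this repeatedly and let $\epsilon\to0$ slowly. This gives at most $n^{1/4}$ tori that carry all but $o(n^2)$ triple points.

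Two distinct circles of rulings share at most two lines. We set aside the $O(n^{1/2})$ lines that lie on two such circles. Let $F$ be the frame of one of our tori. The $i$-th \emph{bundle} of $F$ is the set of remaining lines of $\cL$ that are rulings, through the $i$-th vertex, of one of our tori with frame $F$. We write $n_{F,i}$ for its size and say that its lines \emph{belong} to $F$. All bundles are disjoint.

Let $t_F$ be the number of triple points with one line in each bundle of $F$. Then
\[
t_3=\sum_Ft_F+o(n^2),\qquad t_F\leq n_{F,i}\,n_{F,j}\quad(i\neq j).
\]

\begin{claim}\label{sharp}
We have $E(\one)=o(n^2)$ and $\sum_F\big(\sum_in_{F,i}^2-3t_F\big)=o(n^2)$. All but $o(n^2)$ pairs of lines either belong to the same frame or meet at a quadruple point.
\end{claim}

\begin{proof}
Let $\mathcal V$ be the set of vertices of our frames. For $p\in\mathcal V$, let $d_p\geq0$ be the number of lines through $p$. Then $\sum_{p\in\mathcal V}d_p=o(n^2)$. Since $d(d-4)\geq d^2/5$ for $d\geq5$, Lemma \ref{count} gives
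\[
12E(\one)+\sum_F\Big(\sum_in_{F,i}^2-3t_F\Big)
+\Big(\sum_{p\in\mathcal V}d_p^2-\sum_{F,i}n_{F,i}^2\Big)
+\frac15\sum_{\substack{p\notin\mathcal V\\ d_p\geq5}}d_p^2\ \leq\ o(n^2).
\]
The four terms are non-negative, so each is $o(n^2)$. The third bounds the number of pairs that meet at a vertex without lying in one bundle. The fourth bounds the remaining pairs that meet at points with $d_p\geq5$. Double points, and triple points not counted by any $t_F$, contribute $o(n^2)$ pairs.
\end{proof}

\begin{claim}\label{bounded}
All but $o(n)$ lines belong to a bounded number of frames.
\end{claim}

\begin{proof}
We first check that $\one$ is stable for large $n$. If some point has multiplicity $d\geq2n/3$, then $t_3\leq1+\binom{n-d}{2}\leq 1+n^2/18$. This contradicts Lemma \ref{count}.

By Theorem \ref{dbp} there is a second Hermitian product whose projections $P_L'$ satisfy $\sum_LP_L'=\frac n3\Id$. Put $S_p=\sum_{L\ni p}P_L'-\frac{d_p}{2}P_p'$. Expanding $\tr(\sum_LP'_L)^2=n^2/3$ gives
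\[
\sum_p\tr(S_p^2)=\frac{n^2}{3}-n-\sum_p\frac{d_p(d_p-2)}{2}=2E(\one)=o(n^2).
\]

There is an absolute $\eta>0$ with the following property. If $d_p=4$ and $\tr(S_p^2)<\eta$, then the four normals are at pairwise Fubini-Study distance greater than $\eta$, for the second product. Otherwise we could take a limit of configurations of four points on the sphere with barycentre zero in which two points coincide. The other two would both be antipodal to them, and a cross-ratio would tend to $0$. This contradicts Proposition \ref{quad}.

Partition the dual plane into a bounded number of cells of diameter less than $\eta$. Only $o(n^2)$ pairs of lines in the same cell meet at a quadruple point. Suppose a cell contains $k$ lines, and $k'$ is the largest number of them that belong to one frame. By Claim \ref{sharp}, $k^2\leq kk'+o(n^2)$. Hence $k-k'=o(n)$.
\end{proof}

We return to the original Hermitian product. Along a subsequence, all but $o(n)$ lines belong to a fixed number $r\geq1$ of frames, each holding a positive proportion of the lines. Let $F$ be one of these frames. By Claim \ref{sharp}, its three bundles have the same size up to $o(n)$. Moreover, all but $o(n^2)$ pairs from different bundles of $F$ meet at triple points counted by $t_F$.

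By Lemma \ref{frame}, there are then $\mu_1,\mu_2,\mu_3>0$ such that $\langle A_Le_j,e_j\rangle=\mu_k$ for all but $o(n)$ lines $L$ of the $i$-th bundle. After removing $o(n)$ lines from the bundles, all lines that belong to $F$ are rulings of one torus $\T_F$. Proposition \ref{one} now follows from the next claim.

\begin{claim}
We have $r=1$.
\end{claim}

\begin{proof}
Suppose $r\geq2$. Take any two bundles from different frames $F_1,F_2$, with vertices $q_1,q_2$. By Claim \ref{sharp} their lines meet in a dense set of quadruple points. Only $o(n^2)$ of these points lie on a line outside the $r$ frames, or on two lines of the same frame. We pass to a dense subset on which the four lines lie in four fixed bundles from four different frames, with vertices $q_1,\dots,q_4$. By Proposition \ref{quad} we can also assume that the cross-ratio is constant. The $q_i$ are distinct, because the quadruple point varies.

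The cross-ratio of the four lines $pq_i$ is
\[
\frac{\det(p,q_1,q_2)\det(p,q_3,q_4)}{\det(p,q_1,q_3)\det(p,q_2,q_4)} .
\]
Unless the $q_i$ are collinear, each level set of this function lies on a conic, and a conic contains only $O(n)$ multiple points. So the $q_i$ lie on a line $M$.

Choose affine coordinates $(u,v)$ on $\CP^2\setminus M$ in which the four pencils are the level sets of $u$, $v$, $u+v$ and $u+zv$. Here $z$ is a cross-ratio of the $q_i$. The four circles of rulings become circles $C_1,\dots,C_4$ in $\C\cup\{\infty\}$, where $\infty$ corresponds to $M$. By density there are two values $v\neq v'$, each occurring with at least three values of $u$. Three points determine a circle, so
\[
C_1+v=C_3=C_1+v',\qquad C_1+zv=C_4=C_1+zv' .
\]
Thus $C_1$ is invariant under translation by $v-v'$ and by $z(v-v')$. It follows that $C_1$ is a straight line and that $z$ is real. In particular, $M=q_1q_2$ is a ruling of $\T_{F_1}$.

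The two bundles we started with were arbitrary. So each vertex of $F_2$ is joined to all three vertices of $F_1$ by rulings, and hence lies on $\T_{F_1}$. If unit vectors on $\T_{F_1}$ have $|x_i|^2=\tau_i$, then summing over the orthonormal basis $F_2$ gives $3\tau_i=1$. Therefore unit vectors spanning vertices of different frames have inner product of squared modulus $1/3$.

This applies to all six pairs among the collinear points $q_1,\dots,q_4$. They thus form a regular tetrahedron in the round sphere $M$, so $z=e^{\pm i\pi/3}$. But $z$ is real, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Suppose there is a sequence of flat arrangements with $n\to\infty$, none of which is a weighted Ceva arrangement. Let $\T$ be given by Proposition \ref{one}. Call a line of $\cL$ \emph{stray} if it is neither a ruling of $\T$ nor a side of its frame. There are $o(n)$ stray lines.

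\emph{There are no stray lines.} Suppose $K$ is stray. It misses some vertex, say $e_1$. The rulings in $\cL$ through $e_1$ meet $K$ in $n/3+o(n)$ distinct points, and none of these is a vertex.

At most one of these points is a double point. Indeed, every line orthogonal to $K$ passes through the point $K^\perp$, and $K^\perp\neq\C e_1$ because $K$ is not a side.

At most two of these points lie on a second ruling, since such a point lies in $K\cap\T$. This set is empty if $K$ contains a vertex. Otherwise it has at most two elements, because the equation of $K$ on $\T$ describes a triangle with prescribed side lengths.

Each of the remaining $n/3+o(n)$ points lies on a side or on a stray line other than $K$. Different points lie on different such lines. This is impossible for large $n$.

\emph{The rulings form a Ceva arrangement.} Two rulings through different vertices are never orthogonal. So when both are in $\cL$, their intersection lies on a third line of $\cL$. The intersection is on $\T$, so the third line is the ruling through the remaining vertex.

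Rescale the coordinates so that the rulings in $\cL$ are $x_1=\xi x_2$, $x_2=\xi'x_3$ and $x_3=\xi''x_1$. Here $\xi,\xi',\xi''$ range over finite subsets $G,G',G''$ of the unit circle, and we can assume $1\in G\cap G'$. If $\xi\xi'\xi''=1$ and two of the factors lie in their sets, then so does the third. It follows that $G=G'=G''$ is a finite subgroup, that is, the group of $m$-th roots of unity.

\emph{The weights.} Any two rulings in $\cL$ through different vertices meet at a triple point. By Lemma \ref{frame}, there are constants $\mu_i>0$ such that $\langle A_Le_j,e_j\rangle=\mu_k$ for every ruling $L\in\cL$ through $e_i$. So these rulings have weight $\mu_j+\mu_k$. The $(i,i)$ entry of $\sum A_L=\Id$ shows that the side $x_i=0$ has weight $1-m(\mu_j+\mu_k)$.

Thus $(\cL,a)$ is the arrangement \eqref{ceva}, contrary to our assumption. This proves the existence of $n_0$. The second assertion of the theorem follows from Corollary \ref{finite}. \qed

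\section{Ball quotients}\label{ball}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $X=\mathbb B^2/\Gamma$. Let $b_L\geq2$ and $b_p\geq2$ be the branching orders along the proper transforms of the lines and along the exceptional curves. Put $a_L=1-1/b_L$ and $s=\frac13\sum a_L$.

We first recall the proportionality relations of \cite{BHH}. Pass to a torsion free normal subgroup of $\Gamma$ of finite index. Each ramification curve $C$ is fixed pointwise by a non-trivial isometry. It is therefore totally geodesic and satisfies $2C^2=\chi(C)$. For a component $D$ of the branch divisor, this reads
\[
\frac{2D^2}{b_D}=2-\sum_{D'\neq D}\Big(1-\frac1{b_{D'}}\Big)D\cdot D' .
\]
Applying it first to the exceptional curves and then to the lines gives
\begin{equation}\label{prop}
a_p=1+\frac1{b_p}\quad(d_p\geq3),\qquad\sum_{p\in H,\,d_p\geq3}(a_p-a_H)=s-a_H .
\end{equation}
The second relation says that $\partial E/\partial a_H=0$ for every $H$. Hence $E(a)=0$.

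Next we check stability. If all multiple points are double, then \eqref{prop} gives $n=3$, and we can ignore this single arrangement. Otherwise \eqref{prop} gives $s\geq a_p>1>a_L$ for all $L$ and all $p$ with $d_p\geq3$.

Suppose $s=a_p$. Then all other multiple points on the lines through $p$ are double, and the lines missing $p$ have total weight $s$. For such a line $K$, equation \eqref{prop} gives $s-a_K\leq\frac12(s-a_K)$. This contradicts $a_K<s$. So $a$ is stable and $(\cL,a/s)$ is flat.

Since $a_L\geq1/2$ and $a_p\leq3/2$, all multiplicities are at most $6$. This excludes the Ceva arrangements with $m>6$. By Theorem \ref{thm1}, only finitely many $\cL$ occur.

For fixed $\cL$, the covolume of $\Gamma$ is a constant multiple of $\big(K_X+\sum_D(1-1/b_D)D\big)^2$, and so it is bounded. By Wang's theorem \cite{Wang}, $PU(2,1)$ has only finitely many conjugacy classes of lattices of bounded covolume.
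\end{proof}

\end{document}
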